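\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\dg}{\mathbf{a}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Quadratic uniformity of cusp form coefficients]{Quadratic uniformity of the Fourier coefficients of cusp forms}
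\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda(n)$ be the normalised Fourier coefficients of a Maass cusp form, or of a holomorphic cusp form of any positive real weight, on any non-uniform lattice in $\SL_2(\R)$. We prove that the Gowers $U^3$ norm of $\lambda$ on $\{1,\dots,N\}$ decays like a power of $N$. This gives a power saving for the correlation of $\lambda$ along four-term progressions, and for its correlation with nilsequences of degree two. The latter settles the quadratic case, on long intervals, of a conjecture of Matom\"aki, Shao, Tao and Ter\"av\"ainen.

For newforms we deduce corresponding results over the primes. In particular, the Frobenius traces of an elliptic curve over $\mathbb{Q}$ without complex multiplication take each of the sixteen possible sign patterns on a positive proportion of the four-term progressions of primes.
\end{abstract}

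\maketitle

\section{Introduction}

Ramanujan's function $\tau$, given by
\[ \sum_{n \geq 1} \tau(n) e(nz) = e(z) \prod_{n \geq 1} (1 - e(nz))^{24}, \qquad e(z) := \exp(2\pi i z), \]
is the prototype of the sequences studied in this paper. Its normalised values $\lambda(n) := \tau(n) n^{-11/2}$ are bounded in mean square. One expects their correlation with any bounded sequence of polynomial origin to be smaller than the trivial bound by a power of the length of summation. The following examples indicate what is known. We write $[N] := \{1,\dots,N\}$ and $\T := \R/\Z$, and we always assume $N \geq 2$.

\begin{example}[Linear phases]
Wilton \cite{wilton} proved that
\begin{equation}\label{wilton}
\sum_{n \in [N]} \lambda(n) e(\alpha n) \ll N^{1/2} \log N
\end{equation}
uniformly in $\alpha$. By the circle method this gives a power saving in the sum of $\lambda(n)\lambda(n+h)\lambda(n+2h)$ over $n,h \in [N]$. Finer results on triple correlations may be found in \cite{hklw,lin}.
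\end{example}

\begin{example}[Quadratic phases]\label{ex-pitt}
Pitt \cite{pitt} proved that
\[ \sum_{n \in [N]} \lambda(n) e(\alpha n^2 + \beta n) \ll_\eps N^{15/16 + \eps} \]
uniformly in $\alpha$ and $\beta$, and Liu and Ren \cite{liu-ren} lowered $15/16$ to $7/8$. Such bounds do not control four-term progressions. For that purpose one must also handle bracket quadratics like $e(\alpha n \lfloor \beta n \rfloor)$, and more generally $2$-step nilsequences of arbitrary dimension \cite{gowers,gt-inverse}.
\end{example}

\begin{example}[Nilsequences, with a logarithmic saving]
He and Wang \cite{he-wang} obtained logarithmic decay for the correlation of Hecke eigenvalues with nilsequences. Related results, including linear correlations of $|\lambda|$, are due to Matthiesen \cite{matthiesen-1,matthiesen-2}. These arguments rest on multiplicativity, which is unavailable in half-integral weight or on non-arithmetic groups. Moreover, multiplicativity alone cannot save more than one logarithm, since it places no constraint on the values at primes in $(N/2,N]$.
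\end{example}

\begin{example}[The divisor function]\label{ex-mstt}
The divisor function $d(n)$ is the Eisenstein counterpart of $\lambda(n)$. Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{mstt} showed that, once a main term is removed, it is orthogonal to nilsequences with a power saving, even in short intervals. They conjectured parallel results for holomorphic cusp forms \cite[Remark 1.4]{mstt}, and pointed out that their method depends on a convolution structure which $\lambda$ lacks.
\end{example}

Our aim is to obtain a power saving in all the quadratic problems just mentioned. No arithmetic structure is needed, so we work in the following generality.

\begin{definition}[Cusp forms]
Let $\Gamma$ be a lattice in $\SL_2(\R)$ containing $\left(\begin{smallmatrix} 1 & 1 \\ 0 & 1 \end{smallmatrix}\right)$; every non-uniform lattice has a conjugate of this kind. By a \emph{cusp form} we mean a function $f$ on the upper half-plane of one of two types.

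(i) $f$ is holomorphic and, for some real $k > 0$, the function $y^{k/2}|f(x+iy)|$ is bounded and $\Gamma$-invariant. This allows any unitary multiplier system. For some $\kappa \in (-1,0]$ we then have
\[ f(z) = \sum_{n \geq 1} \lambda(n) (n+\kappa)^{(k-1)/2} e((n+\kappa)z). \]

(ii) $f$ is a Maass cusp form of weight zero for $\Gamma$. We then put $k = \kappa = 0$ and write
\[ f(x+iy) = y^{1/2} \sum_{n \neq 0} \lambda(n) K_\nu(2\pi |n| y) e(nx). \]
All implied constants may depend on the cusp forms under discussion.
\end{definition}

\begin{definition}[Gowers norms]
Let $Z$ be either $\Z$ with counting measure, or a compact abelian group with its probability Haar measure. For $u : Z \to \C$ put $\partial_h u(x) := u(x+h)\overline{u(x)}$, and for $s = 2,3$ put
\[ \|u\|_{U^s(Z)}^{2^s} := \int_{Z^{s+1}} \partial_{h_1} \cdots \partial_{h_s} u(x) \, dx \, dh_1 \cdots dh_s. \]
\end{definition}

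With this normalisation $\|1_{[N]}\|_{U^3(\Z)}$ has order $N^{1/2}$.

\begin{mainthm}
For every cusp form $f$ there is a $\delta = \delta(f) > 0$ such that
\[ \| \lambda 1_P \|_{U^3(\Z)} \ll N^{1/2 - \delta} \]
for all $N$ and all arithmetic progressions $P \subseteq [N]$.
\end{mainthm}

The exponent depends only on the weight and on the spectral gap of $\Gamma$. It is absolute for forms of integral or half-integral weight on congruence groups. The first consequence concerns quadruple correlations.

\begin{theorem}[Four-term correlations]\label{thm-four}
Let $\lambda_0,\dots,\lambda_3$ be the coefficients of cusp forms $f_0,\dots,f_3$, and let $0 \leq j \leq 3$. Then
\[ \sum_{\substack{n,h \geq 1 \\ n + 3h \leq N}} \lambda_0(n) \lambda_1(n+h) \lambda_2(n+2h) \lambda_3(n+3h) \ll N^{2 - \delta(f_j)} \log^4 N. \]
The same holds if the three sequences $\lambda_i$, $i \neq j$, are replaced by arbitrary sequences bounded by $1$.
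\end{theorem}

\begin{definition}[Nilsequences of degree two]
A \emph{nilmanifold of degree two} is a quotient $H/\Delta$ of a connected, simply connected nilpotent Lie group by a lattice, together with a closed connected central subgroup $H_2 \supseteq [H,H]$ in which $H_2 \cap \Delta$ is cocompact. We fix a Riemannian metric on $H/\Delta$, and let $\|F\|_{\Lip}$ be the sum of the supremum of $|F|$ and the Lipschitz constant of $F$. A \emph{polynomial sequence} is a map
\[ g(n) = g_0 g_1^n g_2^{\binom{n}{2}}, \qquad g_0,g_1 \in H, \quad g_2 \in H_2. \]
\end{definition}

The sequences $F(g(n)\Delta)$ include all quadratic phases and all Lipschitz $2$-step nilsequences.

\begin{theorem}[$\lambda$ is orthogonal to quadratic objects]\label{thm-nil}
Let $f$ be a cusp form and put $\delta = \delta(f)$. Let $H/\Delta$ be a nilmanifold of degree two and dimension $m$. Then
\begin{equation}\label{nil-bound}
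\sum_{n \in P} \lambda(n) F(g(n)\Delta) \ll_{H/\Delta} \|F\|_{\Lip} N^{1 - \delta/(2m+3)}
\end{equation}
uniformly in $F : H/\Delta \to \C$, in polynomial sequences $g$, and in progressions $P \subseteq [N]$. Also, uniformly in real $\alpha$ and $\beta$,
\begin{equation}\label{bracket-bound}
\sum_{n \in [N]} \lambda(n) e(\alpha n \lfloor \beta n \rfloor) \ll N^{1-\delta} \log^{1/2} N.
\end{equation}
\end{theorem}

These savings are strong enough to be carried over to the primes. By a \emph{newform} we mean a normalised holomorphic newform of even weight on some $\Gamma_0(Q)$, with trivial character. Put $\vartheta(n) := \log n$ when $n$ is prime, and $\vartheta(n) := 0$ otherwise.

\begin{theorem}[Orthogonality over the primes]\label{thm-primes}
Let $f$ be a newform and let $H/\Delta$ be a nilmanifold of degree two. For every $A > 0$ we have, uniformly in $F$ and in polynomial sequences $g$,
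\[ \sum_{n \in [N]} \vartheta(n) \lambda(n) F(g(n)\Delta) \ll_{A,H/\Delta} \|F\|_{\Lip} N \log^{-A} N. \]
\end{theorem}

For linear phases a result of this kind is due to Fouvry and Ganguly \cite{fouvry-ganguly}. For quadratic phases see \cite{hou}.

\begin{theorem}[Progressions of primes]\label{thm-ap}
Let $f$ be a newform, let $0 \leq j \leq 3$, and let $b_0,\dots,b_3$ be functions from the primes to $[-2,2]$ with $b_j = \lambda$. Then
\[ \sum_{\substack{n,h \geq 1 \\ n + 3h \leq N}} \prod_{i=0}^3 \vartheta(n+ih) b_i(n+ih) = o(N^2), \]
uniformly in the other three functions.
\end{theorem}

\begin{corollary}[Sign patterns]\label{cor-signs}
Let $f$ be a newform without complex multiplication, and let $\epsilon_0,\dots,\epsilon_3 \in \{\pm 1\}$. For large $N$ there are $\gg N^2/\log^4 N$ progressions $p_0 < p_1 < p_2 < p_3 \leq N$ of primes such that $\epsilon_i \lambda(p_i) > 0$ for every $i$.
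\end{corollary}

This applies to $\tau(p)$ and, by modularity, to the Frobenius traces of elliptic curves over $\mathbb{Q}$ without complex multiplication.

\begin{remark}
The proof of the Main Theorem uses no inverse theorem. It starts from the known fact that the $U^3$ norm is preserved by the Fourier transform \cite{eisner-tao,niepel}. The Fourier transform of $\lambda$ is the restriction of $f$ to a long closed horocycle, and this is uniform because the horocycle flow is mixing.

The first step has no counterpart for the $U^4$ norm. Thus we do not prove the conjecture of Example \ref{ex-mstt} in degree three or more, nor in intervals shorter than $N^{1-2\delta}$. For pure quadratic phases our exponent is weaker than those of Example \ref{ex-pitt}.
\end{remark}

\section{A technical reduction}\label{sec-reduction}

In this section we deduce the Main Theorem from two propositions, which are proved in \S\ref{sec-fourier} and \S\ref{sec-horo}. For $u \in \ell^1(\Z)$ put $\widehat u(\theta) := \sum_n u(n) e(n\theta)$, and for $h \in \Z$ and $\xi \in \T$ put
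\begin{equation}\label{ambiguity}
\begin{split}
A_u(h,\xi) &:= \int_\T \widehat u(\theta + \xi) \overline{\widehat u(\theta)} e(-h\theta) \, d\theta \\
&\phantom{:}= \sum_n u(n+h) \overline{u(n)} e((n+h)\xi).
\end{split}
\end{equation}
These are shifted convolution sums with an additive twist. They are hard to estimate for a general twist $\xi$. The first proposition says that only very small twists need be considered.

\begin{proposition}[Small twists control the $U^3$ norm]\label{prop-local}
Let $u \in \ell^1(\Z)$ and $0 < \eps \leq 1/2$. Then
\[ \|u\|_{U^3(\Z)}^8 \leq \frac{1}{\eps} \int_{-\eps}^{\eps} \Big( |A_u(0,\xi)|^4 + \|\widehat u\|_\infty^4 \sup_{h \neq 0} |A_u(h,\xi)|^2 \Big) \, d\xi. \]
\end{proposition}

We apply this to the coefficients of $f$ at height $y$. Put $V(s) := s^{(k-1)/2} e^{-2\pi s}$ if $f$ is holomorphic, and $V(s) := K_\nu(2\pi|s|)$ if $f$ is a Maass form. Define
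\[ u_y(n) := y^{1/2} \lambda(n) V((n+\kappa) y) \]
for the $n$ occurring in the expansion of $f$, and $u_y(n) := 0$ otherwise. In both cases
\begin{equation}\label{height-y}
y^{k/2} f(x+iy) = e(\kappa x) \widehat{u_y}(x), \qquad \text{and so} \qquad \|\widehat{u_y}\|_\infty \ll 1.
\end{equation}

\begin{proposition}[Shifted convolutions with a small twist]\label{prop-horo}
There is an $\eta \in (0,1/5]$, depending only on $\Gamma$ and $k$, such that for $0 < y \leq 1$, $t \in \R$ and all integers $h \neq 0$,
\begin{align*}
|A_{u_y}(0,ty)| &\ll (1+|t|)^{-\eta} + (1+t^2) y^{\eta/8}, \\
|A_{u_y}(h,ty)|^2 &\ll (1+t^2)^2 y^{\eta^2/24}.
\end{align*}
\end{proposition}

\begin{proof}[Proof of the Main Theorem assuming Propositions \ref{prop-local} and \ref{prop-horo}]
Let $0 < y \leq 1/4$, put $T := y^{-\eta^2/120}$, and apply Proposition \ref{prop-local} with $\eps := Ty$. Substituting $\xi = ty$ and using \eqref{height-y} and Proposition \ref{prop-horo}, we obtain
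\begin{equation}\label{smooth-bound}
\|u_y\|_{U^3(\Z)}^8 \ll T^{-4\eta} + T^8 y^{\eta/2} + T^4 y^{\eta^2/24} \ll y^{\eta^3/30}.
\end{equation}

It remains to remove the weight. Fix $s_0 \geq 1$ such that $V$ has no zero in $[s_0,2s_0]$. Let $X \geq 4s_0$ be an integer, let $I \subseteq (X,2X]$ be an interval, and take $y := s_0/X$. Then
\[ \lambda 1_I = y^{-1/2} u_y v, \qquad v(n) := 1_I(n)/V((n+\kappa)y). \]
The function $v$ is bounded and has bounded variation. By Lemma \ref{lem-cutoff} it is a superposition of linear phases of total mass $O(\log X)$. The indicator of a residue class is an average of linear phases. Multiplication by a linear phase does not change the $U^3$ norm, so the triangle inequality and \eqref{smooth-bound} give
\[ \|\lambda 1_{P \cap (X,2X]}\|_{U^3(\Z)} \ll X^{1/2 - \eta^3/240} \log X \]
for every progression $P$. Summing over powers of two $X \leq N$ proves the theorem with $\delta := \eta^3/250$.
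\end{proof}

The same decomposition, with \eqref{height-y} in place of \eqref{smooth-bound}, recovers \eqref{wilton} for all our cusp forms. Likewise \eqref{height-y} and Parseval's identity give
\begin{equation}\label{mean-square}
\sum_{n \in [N]} |\lambda(n)|^2 \ll N.
\end{equation}
We have made no attempt to optimise $\delta$.

\section{The \texorpdfstring{$U^3$}{U3} norm and the Fourier transform}\label{sec-fourier}

We begin with the identity mentioned in the introduction, whose proof we include.

\begin{lemma}[Fourier invariance]\label{lem-dual}
For $u \in \ell^1(\Z)$ we have
\[ \|u\|_{U^3(\Z)}^8 = \sum_h \int_\T |A_u(h,\xi)|^4 \, d\xi = \|\widehat u\|_{U^3(\T)}^8. \]
\end{lemma}

\begin{proof}
On either group, the $U^2$ norm of a function is the $L^4$ norm of its Fourier transform. The two expressions in \eqref{ambiguity} therefore give
\[ \int_\T |A_u(h,\xi)|^4 \, d\xi = \|\partial_h u\|_{U^2(\Z)}^4, \qquad \sum_h |A_u(h,\xi)|^4 = \|\partial_\xi \widehat u\|_{U^2(\T)}^4. \]
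Sum the first identity over $h$, and integrate the second over $\xi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-local}]
Put $R(\xi) := \sum_h |A_u(h,\xi)|^4 = \|\partial_\xi \widehat u\|_{U^2(\T)}^4$. The point is that $R$ is positive definite. To see this, write $S_{\alpha,\beta} := \partial_\alpha \partial_\beta \widehat u$. The operators $\partial$ commute, so
\[ R(\xi) = \int_{\T^2} \int_\T S_{\alpha,\beta}(\theta + \xi) \overline{S_{\alpha,\beta}(\theta)} \, d\theta \, d\alpha \, d\beta. \]
The inner integral is an autocorrelation, and hence has non-negative Fourier coefficients as a function of $\xi$. The same is then true of $R$.

The kernel $J(\xi) := \eps^{-1} \max(1 - |\xi|/\eps, 0)$ on $[-1/2,1/2]$ also has non-negative Fourier coefficients, and it has integral $1$. Keeping only the zero frequency in Parseval's identity, and using Lemma \ref{lem-dual}, we find that
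\[ \|u\|_{U^3(\Z)}^8 = \int_\T R \leq \int_\T RJ \leq \frac{1}{\eps} \int_{-\eps}^\eps R(\xi) \, d\xi. \]
Finally $\sum_h |A_u(h,\xi)|^2 = \|\partial_\xi \widehat u\|_2^2 \leq \|\widehat u\|_\infty^4$. The terms of $R(\xi)$ with $h \neq 0$ therefore contribute at most $\|\widehat u\|_\infty^4 \sup_{h \neq 0} |A_u(h,\xi)|^2$.
\end{proof}

\section{Correlations along closed horocycles}\label{sec-horo}

We now prove Proposition \ref{prop-horo}. Put $G := \SL_2(\R)$, give $Y := \Gamma \backslash G$ its invariant probability measure, and write
\[ \nn(x) := \begin{pmatrix} 1 & x \\ 0 & 1 \end{pmatrix}, \qquad \dg(y) := \begin{pmatrix} y^{1/2} & 0 \\ 0 & y^{-1/2} \end{pmatrix}. \]
Thus $\nn(x) \dg(y) \nn(t) = \nn(x+ty) \dg(y)$. The group $G$ acts on functions on $Y$ by right translation, which we denote by $\Phi \mapsto g \cdot \Phi$. Fix a basis $D_1,D_2,D_3$ of left-invariant vector fields, and for smooth $\Phi$ put
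\[ \|\Phi\| := \|\Phi\|_\infty + \sum_{j=1}^3 \|D_j \Phi\|_\infty. \]
The adjoint action of $\nn(t)$ has norm $O(1+t^2)$, so
\begin{equation}\label{growth}
\|\nn(t) \cdot \Phi\| \ll (1+t^2) \|\Phi\|.
\end{equation}

Our only input is the polynomial decay of matrix coefficients; see \cite{ratner} and \cite[\S 9]{venkatesh}. For every lattice $\Gamma$ there is an $\eta > 0$ such that
\begin{equation}\label{mixing}
\int_Y (g \cdot \Phi_1) \overline{\Phi_2} = \int_Y \Phi_1 \int_Y \overline{\Phi_2} + O\big( |g|^{-\eta} \|\Phi_1\| \|\Phi_2\| \big),
\end{equation}
where $|g|$ is the operator norm of the matrix $g$. By Selberg's eigenvalue bound, $\eta = 1/5$ is admissible for congruence groups. In general we decrease $\eta$ so that $\eta \leq 1/5$ and, if $f$ is holomorphic, $\eta \leq k$.

The first part of the next lemma is a form of the equidistribution of closed horocycles \cite{sarnak}, proved by Margulis's thickening argument. The argument for the second part is due to Venkatesh \cite[\S 3]{venkatesh}.

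\begin{lemma}[Fourier coefficients on a closed horocycle]\label{lem-horo}
Let $\Phi : Y \to \C$ be smooth, and let $0 < y \leq 1$. Then
\begin{equation}\label{equid}
\int_0^1 \Phi(\nn(x)\dg(y)) \, dx = \int_Y \Phi + O(y^{\eta/8} \|\Phi\|),
\end{equation}
and, uniformly in integers $h \neq 0$,
\begin{equation}\label{twisted}
\Big| \int_0^1 \Phi(\nn(x)\dg(y)) e(-hx) \, dx \Big|^2 \ll y^{\eta^2/24} \|\Phi\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be the two-dimensional group of lower triangular matrices in $G$ with positive diagonal. The products $\nn(x)b$ with $b \in B$ form an open set. On it, Haar measure is the product of $dx$ and a smooth measure on $B$.

Let $0 < \eps \leq 1$, and let $\rho \geq 0$ be a bump function on the $\eps$-neighbourhood of the identity in $B$. Extend $\nn(x)b \mapsto \rho(b)$ by zero to a function $\psi$ on $\nn(\Z) \backslash G$, and put
\[ \Theta(g) := \sum_{\gamma \in \nn(\Z) \backslash \Gamma} \psi(\gamma g). \]
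Normalise $\rho$ so that $\int_Y \Theta = 1$. The support of $\psi$ lies in a fixed compact set, so the sum has boundedly many non-zero terms, and $\|\Theta\| \ll \eps^{-3}$.

By unfolding, $\int_Y (\dg(y) \cdot \Phi) \Theta$ is an average of the integrals $\int_0^1 \Phi(\nn(x) b \dg(y)) \, dx$ over $b$ in the support of $\rho$. The map $b \mapsto \dg(y)^{-1} b \dg(y)$ fixes the diagonal and multiplies the lower left entry by $y \leq 1$. Hence each of these integrals is within $O(\eps \|\Phi\|)$ of the left side of \eqref{equid}. Now \eqref{mixing} gives \eqref{equid} with error $O((\eps + \eps^{-3} y^{\eta/2}) \|\Phi\|)$, and we take $\eps := y^{\eta/8}$.

In proving \eqref{twisted} we may subtract a constant and assume that $\int_Y \Phi = 0$. For $S \geq 1$ put
\[ \Phi_S := \frac{1}{S} \int_0^S e(-hsy) \, \nn(s) \cdot \Phi \, ds. \]
The substitution $x \mapsto x + sy$ shows that the integral in \eqref{twisted} is unchanged when $\Phi$ is replaced by $\Phi_S$. By \eqref{mixing} we have $\int_Y |\Phi_S|^2 \ll S^{-\eta} \|\Phi\|^2$. By \eqref{growth}, the Leibniz rule and the bound $\|\Phi_S\|_\infty \leq \|\Phi\|_\infty$, we have $\| |\Phi_S|^2 \| \ll S^2 \|\Phi\|^2$. Cauchy--Schwarz and \eqref{equid} therefore bound the left side of \eqref{twisted} by
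\[ \int_0^1 |\Phi_S(\nn(x)\dg(y))|^2 \, dx \ll (S^{-\eta} + S^2 y^{\eta/8}) \|\Phi\|^2. \]
Take $S := y^{-\eta/24}$.
\end{proof}

A form of real weight does not itself define a function on $Y$, but the products that we need do.

\begin{lemma}[Lifting a derivative]\label{lem-lift}
For each $t \in \R$ there is a smooth function $\Psi_t$ on $Y$ such that
\begin{itemize}
\item[(i)] $\Psi_t(\nn(x)\dg(y)) = y^k f(x+ty+iy) \overline{f(x+iy)}$;
\item[(ii)] $\|\Psi_t\| \ll 1 + t^2$;
\item[(iii)] $\int_Y \Psi_t \ll (1+|t|)^{-\eta}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $f$ is a Maass form, put $\Phi(g) := f(gi)$. Then $\|\Phi\| \ll 1$ and $\int_Y \Phi = 0$. The function $\Psi_t := (\nn(t) \cdot \Phi) \overline{\Phi}$ has the required properties by \eqref{growth} and \eqref{mixing}.

Now let $f$ be holomorphic. If $g \in G$ has bottom row $(c,d)$, put $f_g(z) := (cz+d)^{-k} f(gz)$, with any branch of the power. Then
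\begin{equation}\label{modulus}
(\Im z)^{k/2} |f_g(z)| = (\Im gz)^{k/2} |f(gz)| \ll 1.
\end{equation}
Define $\Psi_t(g) := f_g(i+t) \overline{f_g(i)}$. This is independent of the branch, and it satisfies (i). For $\gamma \in \Gamma$, the holomorphic functions $f_{\gamma g}$ and $f_g$ have the same modulus by \eqref{modulus}. They therefore differ by a unimodular constant, and so $\Psi_t$ descends to $Y$.

By \eqref{modulus} and Cauchy's estimate, $f_g$ and $f_g'$ are $O(1)$ on the line $\Im z = 1$, uniformly in $g$. Up to a unimodular constant, $f_{g \exp(sD_j)}$ equals $(f_g)_{\exp(sD_j)}$. The derivative of the latter at $s = 0$ has the form $p_2(z) f_g'(z) + p_1(z) f_g(z)$, where $p_1$ and $p_2$ are fixed polynomials of degree at most two. This proves (ii).

For (iii), consider
\[ \mathcal{K}(z,w) := \int_Y f_g(z) \overline{f_g(w)} \, dg. \]
This is holomorphic in $z$ and antiholomorphic in $w$, so it is determined by its values on the diagonal. By \eqref{modulus} and the invariance of the measure, $\mathcal{K}(z,z) = C (\Im z)^{-k}$ for a constant $C$. Hence $\mathcal{K}(z,w) = C ((z - \overline w)/2i)^{-k}$. In particular $\int_Y \Psi_t = C(1 - it/2)^{-k}$.
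\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-horo}]
By \eqref{ambiguity}, \eqref{height-y} and Lemma \ref{lem-lift}(i),
\[ A_{u_y}(h,ty) = e(-\kappa t y) \int_0^1 \Psi_t(\nn(x)\dg(y)) e(-hx) \, dx. \]
Apply Lemma \ref{lem-horo} and parts (ii) and (iii) of Lemma \ref{lem-lift}.
\end{proof}

The Main Theorem is now proved, and we turn to its consequences.

\section{Four-term correlations}\label{sec-four}

In our generality $\lambda$ need not satisfy any bound of Ramanujan type, so the usual von Neumann inequality cannot be applied to four cusp forms directly. Their Fourier transforms, however, are well controlled by \eqref{wilton}.

\begin{proof}[Proof of Theorem \ref{thm-four}]
Put $u_i := \lambda_i 1_{[N]}$. Expand the cutoff $1_{[N]}(h)$ by Lemma \ref{lem-cutoff}, and write $e(-h\theta) = e(n\theta) e(-(n+h)\theta)$. At the cost of a factor $O(\log N)$, it suffices to bound
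\[ \Sigma := \sum_{n,h \in \Z} u_0(n) u_1(n+h) u_2(n+2h) u_3(n+3h), \]
where $u_0$ and $u_1$ have been multiplied by linear phases. These phases affect none of the norms below.

A quadruple $(n_0,\dots,n_3)$ is a progression exactly when $n_0 - 2n_1 + n_2 = 0$ and $n_1 - 2n_2 + n_3 = 0$. Thus
\[ \Sigma = \int_{\T^2} \widehat{u_0}(\theta) \widehat{u_1}(\xi - 2\theta) \widehat{u_2}(\theta - 2\xi) \widehat{u_3}(\xi) \, d\theta \, d\xi. \]
Lemmas \ref{lem-gvn} and \ref{lem-dual} give
\[ |\Sigma| \leq \|u_j\|_{U^3(\Z)} \prod_{i \neq j} \|\widehat{u_i}\|_\infty, \]
and the first claim follows from the Main Theorem and \eqref{wilton}.

Suppose instead that the $u_i$ with $i \neq j$ are bounded by $1$. Embed $[N]$ in $\Z/p\Z$, where $p$ is a prime in $(2N,4N]$. This creates no new progressions or parallelepipeds. Lemma \ref{lem-gvn} now gives
\[ |\Sigma| \leq p^2 \|u_j\|_{U^3(\Z/p\Z)} = p^{3/2} \|u_j\|_{U^3(\Z)}, \]
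and we again apply the Main Theorem.
\end{proof}

\section{Orthogonality to quadratic objects}\label{sec-nil}

To prove Theorem \ref{thm-nil} we need the easy direction of the inverse theorem for the $U^3$ norm (compare \cite[\S 12]{gt-inverse}). We give a version with polynomial losses which applies to unbounded functions. Say that a sequence has \emph{mass at most $R$} if it can be written as $\sum_j c_j e(\theta_j n)$ with $\sum_j |c_j| \leq R$.

\begin{lemma}\label{lem-converse}
Let $u$ be supported on $[N]$. Suppose that $\phi : \Z \to \C$ is such that $\partial_h \phi$ has mass at most $R$ for every $h$. Then
\[ \sum_n u(n) \phi(n) \ll (RN)^{1/2} \|u\|_{U^3(\Z)}. \]
\end{lemma}

\begin{proof}
If $v$ is supported on $[N]$ then $\widehat v = \widehat v * \widehat{1_{[N]}}$. Since $\|\widehat{1_{[N]}}\|_{4/3} \ll N^{1/4}$, H\"older's inequality gives $\|\widehat v\|_\infty \ll N^{1/4} \|v\|_{U^2(\Z)}$. Hence
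\[ \Big| \sum_n u(n)\phi(n) \Big|^2 = \sum_{|h| < N} \sum_n \partial_h u(n) \partial_h \phi(n) \ll R N^{1/4} \sum_{|h| < N} \|\partial_h u\|_{U^2(\Z)}. \]
By H\"older's inequality again, the last sum is $O(N^{3/4} \|u\|_{U^3(\Z)}^2)$.
\end{proof}

\begin{proof}[Proof of \eqref{nil-bound}]
Constants may depend on $H/\Delta$. Suppose first that $F$ is smooth. Fourier expansion along the central torus $H_2/(H_2 \cap \Delta)$ gives $F = \sum_\chi F_\chi$, where $F_\chi(zx) = \chi(z) F_\chi(x)$ for $z \in H_2$. Integration by parts shows that
\begin{equation}\label{vertical}
\sum_\chi \|F_\chi\|_{C^{m+1}} \ll \|F\|_{C^{2m+2}}.
\end{equation}

Fix $\chi$ and put $\phi(n) := F_\chi(g(n)\Delta)$. For each $h$ write $g(h) = b_h \gamma_h$, where $\gamma_h \in \Delta$ and $b_h$ lies in a fixed compact set. We have $\gamma_h g_1 \gamma_h^{-1} = g_1 z_h$ for some $z_h \in H_2$. Since $H_2$ is central,
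\[ g(n+h)\Delta = g(h) g_1^n g_2^{\binom n2 + nh} \Delta = b_h g_1^n z_h^n g_2^{\binom n2 + nh} \Delta. \]
Comparing this with the case $h = 0$, we obtain
\[ \partial_h \phi(n) = \chi(z_h z_0^{-1} g_2^h)^n E_h(g_1^n), \qquad E_h(x) := F_\chi(b_h x \Delta) \overline{F_\chi(b_0 x \Delta)}. \]
The function $E_h$ is invariant under $H_2$, so it descends to the torus $H/H_2\Delta$. There its $C^{m+1}$ norm is $O(\|F_\chi\|_{C^{m+1}}^2)$, uniformly in $h$. Expanding it in a Fourier series shows that $\partial_h \phi$ has mass $O(\|F_\chi\|_{C^{m+1}}^2)$. Lemma \ref{lem-converse}, the Main Theorem and \eqref{vertical} now give
\[ \sum_{n \in P} \lambda(n) F(g(n)\Delta) \ll \|F\|_{C^{2m+2}} N^{1-\delta}. \]

In general, normalise so that $\|F\|_{\Lip} = 1$. Mollification gives a smooth $F_\eps$ with $\|F - F_\eps\|_\infty \ll \eps$ and $\|F_\eps\|_{C^{2m+2}} \ll \eps^{-2m-2}$. By \eqref{mean-square}, the sum in \eqref{nil-bound} is then $O(\eps N + \eps^{-2m-2} N^{1-\delta})$. Take $\eps := N^{-\delta/(2m+3)}$.
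\end{proof}

\begin{proof}[Proof of \eqref{bracket-bound}]
Replacing $\beta$ by $\max_{n \in [N]} \lfloor \beta n \rfloor/n$ does not change $\lfloor \beta n \rfloor$ for $n \in [N]$. So we may assume that $\beta$ is rational, with denominator $q \leq N$. Put $\phi(n) := e(\alpha n \lfloor \beta n \rfloor)$ and $\{x\} := x - \lfloor x \rfloor$. Then
\[ \partial_h \phi(n) = e\big( \{\alpha h\} \beta n - \{\alpha h\} \{\beta n\} + \alpha (n+h)(\lfloor \beta h \rfloor + c) \big), \]
where $c = 1$ if $\{\beta n\} + \{\beta h\} \geq 1$, and $c = 0$ otherwise.

This is a sum of two terms $e(\theta n) E(\{\beta n\})$, in which $E$ has size and variation $O(1)$ on $[0,1)$. By partial summation, the $r$th Fourier coefficient of $a \mapsto E(\{a/q\})$ on $\Z/q\Z$ is $O(1/(1+|r|))$ for $|r| \leq q/2$. Hence $\partial_h \phi$ has mass $O(\log N)$. Apply Lemma \ref{lem-converse} and the Main Theorem.
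\end{proof}

\section{Primes, I: Orthogonality to nilsequences}\label{sec-primes}

We prove Theorem \ref{thm-primes} by Vinogradov's method, in the form which Green and Tao developed for the M\"obius function \cite{gt-quadratic,gt-mobius}. Their treatment of Type II sums does not depend on the coefficients, and we reproduce it in Lemma \ref{lem-typeII}. The new difficulty is in the Type I sums, whose inner variable is weighted by $\lambda$. These are handled by Theorem \ref{thm-nil}.

We may assume that $F$ is real, that $\|F\|_{\Lip} \leq 1$, that $A \geq 1$ and that $N$ is large. Let $B$ be a constant, chosen below in terms of $A$ and $H/\Delta$. Proposition \ref{prop-decomp} provides a number $M$ with $\log N \leq M \ll \log^{O_B(1)} N$, and a partition of $[N]$ into at most $M^{A+3}$ progressions $P$. In the notation of that proposition, we have on $[N]$
\begin{equation}\label{split}
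F(g(n)\Delta) = \sum_P c_P 1_P(n) + v(n), \qquad v(n) = \sum_P \phi_P(n) + O(\log^{-A} N),
\end{equation}
where $\phi_P(n) := 1_P(n) F_P(g_P(n)\Delta_P)$. Extend $v$ by zero outside $[N]$. We write $a \sim K$ for $K < a \leq 2K$.

\begin{lemma}[Type II sums]\label{lem-typeII}
There is a constant $C_1$, depending only on $H/\Delta$, with the following property. Suppose that $\log^{-O_{A,B}(1)} N \leq \sigma \leq 1/M$, that $K,L \geq N^{1/3}$ and that $KL \leq N$. If
\begin{equation}\label{box}
\sum_{a,a' \sim K} \Big| \sum_{l \sim L} \phi_P(al) \overline{\phi_P(a'l)} \Big|^2 \geq \sigma N^2,
\end{equation}
then $g_P$ is not totally $\sigma^{C_1}$-equidistributed on $[N]$.
\end{lemma}

\begin{proof}
Write $X \lessapprox X'$ to mean $X \leq \sigma^{-C} X'$ for some $C$ depending only on $H/\Delta$. Since $|\phi_P| \leq 2$, the hypothesis gives $KL \gtrapprox N$. It also shows that the inner sum has modulus $\gtrapprox L$ for $\gtrapprox K^2$ pairs $(a,a')$.

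For such a pair, the $l \sim L$ with $al, a'l \in P$ form a progression of length $\gtrapprox L$. The function $F_P \otimes \overline{F_P}$ has mean zero and Lipschitz norm $\lessapprox 1$. So we may apply Proposition \ref{prop-leibman} to the sequence $l \mapsto (g_P(al), g_P(a'l))$ in $H_P \times H_P$.

There are $\lessapprox 1$ possibilities for the resulting horizontal character $(\psi_1,\psi_2)$. We may therefore assume that it is the same for $\gtrapprox K^2$ pairs, and by symmetry that $\psi_1 \neq 0$. Let $\beta_j$ and $\beta_j'$ be the coefficients of $n^j$ in $\psi_1(g_P(n))$ and $\psi_2(g_P(n))$. For these pairs,
\[ \|\beta_j a^j + \beta_j' a'^j\|_\T \lessapprox L^{-j} \qquad (j = 1,2), \]
where $\|\cdot\|_\T$ is the distance to the nearest integer.

Fix an $a'$ which occurs with $\gtrapprox K$ values of $a$. For two of these values $a_1 > a_2$, subtract the corresponding inequalities and put $r := a_1 - a_2$, $s := a_1 + a_2$. We obtain $\gtrapprox K^2$ pairs of positive integers $r,s \leq 4K$ with
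\[ \|\beta_1 r\|_\T \lessapprox L^{-1}, \qquad \|\beta_2 rs\|_\T \lessapprox L^{-2}. \]
Apply Lemma \ref{lem-vin} to the first inequality. For the second, apply it in the variable $s$ for $\gtrapprox K$ values of $r$, pigeonhole the resulting multiplier, and then apply it in the variable $r$. The hypotheses of that lemma hold because $K,L \geq N^{1/3}$.

Multiplying the multipliers together, we obtain $1 \leq q \lessapprox 1$ with $\|q\beta_j\|_\T \lessapprox N^{-j}$ for $j = 1,2$. Thus $e(q\psi_1(g_P(n)))$ stays within $1/2$ of a unimodular constant on an initial segment of $[N]$ of length $\gtrapprox N$. The function $e(q\psi_1)$ has mean zero and Lipschitz norm $\lessapprox 1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-primes}]
Let $\Lambda_f$ and $\mu_f$ be the Dirichlet coefficients of $-L'/L(s,f)$ and $1/L(s,f)$, where $L(s,f) := \sum \lambda(n) n^{-s}$. By Deligne's theorem \cite{deligne}, $|\lambda|$ and $|\mu_f|$ are at most the divisor function, and $|\Lambda_f|$ is at most twice the von Mangoldt function. Also $\Lambda_f(p) = \lambda(p) \log p$. Higher prime powers contribute $O(N^{1/2} \log N)$, so it suffices to bound $\sum_{n \leq N} \Lambda_f(n) F(g(n)\Delta)$.

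\emph{The major arc part.} For all $A', A'' > 0$ and all progressions $P \subseteq [N]$ of common difference at most $\log^{A''} N$, one has
\[ \sum_{n \in P} \Lambda_f(n) \ll_{A',A''} N \log^{-A'} N. \]
This is the prime number theorem for the twists $L(s,f \otimes \chi)$ \cite[Chapter 5]{iwaniec-kowalski}, which have no Siegel zeros \cite{hoffstein-ramakrishnan}. It shows that the first term of \eqref{split} contributes $O(N \log^{-A} N)$. It remains to treat $v$.

Let the subscripts $\leq$ and $>$ denote restriction to $n \leq N^{1/3}$ and to $n > N^{1/3}$. Since $\mu_f$ is the convolution inverse of $\lambda$, and $\Lambda_f * \lambda = \lambda \log$, we have Vaughan's identity
\begin{equation}\label{vaughan}
\Lambda_f = \Lambda_{f,\leq} + \mu_{f,\leq} * (\lambda \log) - \mu_{f,\leq} * \Lambda_{f,\leq} * \lambda + \Lambda_{f,>} * (\mu_{f,>} * \lambda).
\end{equation}
We sum each term against $v$. The first contributes $O(N^{1/3})$.

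\emph{Type I sums.} Put $\delta' := \delta/(2m+3)$. For each $a \geq 1$ the map $l \mapsto g(al)$ is a polynomial sequence, and each set $\{l : al \in P\}$ is a progression. Hence \eqref{nil-bound} and the first identity in \eqref{split} give
\[ \sum_{l \leq X} \lambda(l) v(al) \ll M^{A+3} (N/a)^{1-\delta'} \qquad (X \leq N/a). \]
In the second and third terms of \eqref{vaughan} we have $a \leq N^{2/3}$, and the coefficient of $a$ is $N^{o(1)}$. After partial summation these terms contribute at most $N^{1 - \delta'/3 + o(1)}$.

\emph{Type II sums.} Put $\alpha := \Lambda_{f,>}$ and $\beta := \mu_{f,>} * \lambda$. Both are supported on $n > N^{1/3}$, and $|\beta|$ is at most the fourfold divisor function. The error term in \eqref{split} therefore contributes $O(N \log^{4-A} N)$.

Set $\sigma := M^{-8A-56}$ and $B := (8A+56) C_1$. Then every $g_P$ is totally $\sigma^{C_1}$-equidistributed, so \eqref{box} fails. Two applications of Cauchy--Schwarz and the standard divisor moment bounds give
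\begin{align*}
\Big| \sum_{a \sim K} \sum_{l \sim L} \alpha(a) \beta(l) \phi_P(al) \Big| &\leq \sigma^{1/4} N^{1/2} \Big( \sum_{a \sim K} |\alpha(a)|^2 \sum_{l \sim L} |\beta(l)|^2 \Big)^{1/2} \\
&\ll \sigma^{1/4} N \log^9 N.
\end{align*}
There are $O(\log^2 N)$ dyadic pairs $(K,L)$ and at most $M^{A+3}$ progressions. Since $M \geq \log N$, the total is $O(N \log^{-A} N)$. As $A$ was arbitrary, the theorem follows.
\end{proof}

\section{Primes, II: Progressions and sign patterns}\label{sec-signs}

\begin{proof}[Proof of Theorem \ref{thm-ap}]
Let $w$ tend to infinity sufficiently slowly, and put $W := \prod_{p \leq w} p$ and $N' := N/W$. We may assume that $W \leq \log N$. Progressions with a term below $2WN'^{3/5}$ contribute $O(N^{8/5} \log^5 N)$ in total, so we are free to discard any of them.

Write $n = Wn' + r$ and $h = Wh' + s$ with $0 \leq r,s < W$. Then
\[ n + ih = W(n' + ih' + c_i) + r_i, \qquad 0 \leq c_i \leq 3, \quad 0 \leq r_i < W. \]
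We need only consider pairs $(r,s)$ for which every $r_i$ is coprime to $W$. Modulo a prime $p \geq 5$ there are $(p-1)(p-3)$ such pairs, so their total number is $O(W^2 (\varphi(W)/W)^4)$.

Fix one such pair. For $x \geq N'^{3/5}$ with $Wx + r_i \leq N$ put
\[ u_i(x) := \frac{\varphi(W)}{2W} \vartheta(Wx + r_i) b_i(Wx + r_i), \]
and put $u_i(x) := 0$ otherwise. We check that $u_j$ satisfies the hypothesis of Proposition \ref{prop-transfer}.

A polynomial sequence $g$ extends to real arguments by means of one-parameter subgroups, and $n \mapsto g((n - r_j)/W)$ is again a polynomial sequence. The indicator of $n \equiv r_j \pmod W$ is an average of linear phases, each of which can be absorbed by passing to $H/\Delta \times \T$. Theorem \ref{thm-primes} therefore gives
\[ \sum_x u_j(x) F(g(x)\Delta) \ll_{H/\Delta} \|F\|_{\Lip} N \log^{-2} N \ll \|F\|_{\Lip} N'/\log N, \]
uniformly in $g$ and $r_j$.

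By Proposition \ref{prop-transfer}, each pair $(r,s)$ contributes $o((W/\varphi(W))^4 N'^2)$, uniformly. Summing over the pairs gives $o(N^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-signs}]
All sums below run over progressions $p_0 < p_1 < p_2 < p_3 \leq N$ of primes. The weight $|\lambda(p)| + \epsilon_i \lambda(p)$ lies in $[0,4]$, and it vanishes unless $\epsilon_i \lambda(p) > 0$. Expanding the product and applying Theorem \ref{thm-ap} to fifteen of the sixteen terms, we get
\[ \sum \prod_{i=0}^3 \big( |\lambda(p_i)| + \epsilon_i \lambda(p_i) \big) \log p_i = \sum \prod_{i=0}^3 |\lambda(p_i)| \log p_i + o(N^2). \]
It suffices to show that the sum on the right is $\gg N^2$.

We have $\sum \prod_i \log p_i \gg N^2$ by \cite{gt-linear}. Fix $\rho > 0$. By the Sato--Tate law \cite{bght}, the number of $p \leq N$ with $|\lambda(p)| \leq \rho$ is $O((\rho + o(1)) N/\log N)$. Each prime $p$ lies in $O(N/\log^3 N)$ of our progressions, uniformly in $p$. This follows from the upper bound sieve, since once the position of $p$ is fixed we sift the common difference by three classes modulo every prime $\ell \geq 5$ other than $p$.

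Thus the progressions in which some $|\lambda(p_i)| \leq \rho$ contribute $O((\rho + o(1)) N^2)$ to $\sum \prod_i \log p_i$. If $\rho$ is small, the remaining progressions contribute $\gg N^2$, and for them $\prod_i |\lambda(p_i)| \geq \rho^4$.
\end{proof}

\appendix

\section{Some tools from harmonic analysis}

\begin{lemma}[Removing a cutoff]\label{lem-cutoff}
Let $v : \Z \to \C$ be supported on an interval of length at most $X$, where $X \geq 2$. Suppose that $\|v\|_\infty + \sum_n |v(n+1) - v(n)| \ll 1$. Then
\[ v(n) = \int_\T \widehat v(\theta) e(-n\theta) \, d\theta, \qquad \int_\T |\widehat v| \ll \log X. \]
\end{lemma}

\begin{proof}
The first formula is Fourier inversion. The second follows from the bound $|\widehat v(\theta)| \ll \min(X, \|\theta\|_\T^{-1})$, which is given by partial summation.
\end{proof}

\begin{lemma}[Generalised von Neumann inequality]\label{lem-gvn}
Let $Z$ be $\T$ or $\Z/p\Z$, with $p$ prime. Let $L_0,\dots,L_3$ be integer linear forms in two variables, pairwise independent over $\mathbb{Q}$ or modulo $p$ respectively. For bounded measurable $u_i : Z \to \C$ we have
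\[ \Big| \int_{Z^2} \prod_{i=0}^3 u_i(L_i(x)) \, dx \Big| \leq \|u_0\|_{U^3(Z)} \prod_{i=1}^3 \|u_i\|_\infty. \]
\end{lemma}

\begin{proof}
For $i = 1,2,3$ choose a primitive vector $e_i \in \Z^2$ with $L_i(e_i) = 0$, and put $c_i := L_0(e_i)$. Multiplication by $c_i$ preserves Haar measure on $Z$.

Replace $x$ by $x + t_1 e_1 + t_2 e_2 + t_3 e_3$ and average over $t \in Z^3$. For $i \geq 1$ the $i$th factor is independent of $t_i$, so three applications of Cauchy--Schwarz remove these factors at the cost of their suprema. What remains, for each $x$, is the eighth root of the integral of
\[ \partial_{c_1h_1} \partial_{c_2h_2} \partial_{c_3h_3} u_0\big(L_0(x) + c_1t_1 + c_2t_2 + c_3t_3\big) \]
over $t,h \in Z^3$. This integral equals $\|u_0\|_{U^3(Z)}^8$.
\end{proof}

The last tool is a lemma of Vinogradov, in the form given in \cite[Lemma A.4]{gt-quadratic}.

\begin{lemma}\label{lem-vin}
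Let $I$ be an interval of integers. Suppose that $\|\beta r\|_\T \leq \delta_1$ for at least $\delta_2 |I|$ values of $r \in I$, where $0 < 4\delta_1 \leq \delta_2 < 1$ and $|I| > 2\delta_2^{-2}$. Then there is an integer $1 \leq q \ll \delta_2^{-O(1)}$ with $\|q\beta\|_\T \ll \delta_1 \delta_2^{-O(1)}/|I|$.
\end{lemma}

\section{Results quoted on nilsequences}

The three results here are due to Green and Tao, and are used only in \S\ref{sec-primes} and \S\ref{sec-signs}. We refer to \cite{gt-orbits} for rational Mal'cev bases and the metrics they define. On a fixed nilmanifold these metrics are comparable to any Riemannian one.

A sequence $g$ is \emph{totally $\sigma$-equidistributed on $[N]$} if
\[ \Big| \sum_{n \in P} F(g(n)\Delta) \Big| \leq \sigma \|F\|_{\Lip} |P| \]
for all $F$ of mean zero and all progressions $P \subseteq [N]$ with $|P| \geq \sigma N$. A \emph{horizontal character} is a continuous homomorphism $\psi : H \to \R$ with $\psi(\Delta) \subseteq \Z$. In Mal'cev coordinates it is given by an integer vector, whose size is denoted by $|\psi|$. If the basis is $R$-rational then $\|e(\psi)\|_{\Lip} \ll R^{O(1)} (1 + |\psi|)$.

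\begin{proposition}[Quantitative Leibman theorem]\label{prop-leibman}
Let $0 < \sigma < 1/2$, and let $H/\Delta$ have degree two, dimension $m$ and a $\sigma^{-1}$-rational Mal'cev basis. Suppose that a polynomial sequence $g$ is not totally $\sigma$-equidistributed on $[L]$. Then there is a horizontal character with $0 < |\psi| \leq \sigma^{-O_m(1)}$ such that
\[ \psi(g(n)) = \beta_2 n^2 + \beta_1 n + \beta_0, \qquad \|\beta_j\|_\T \leq \sigma^{-O_m(1)} L^{-j} \quad (j = 1,2). \]
\end{proposition}

This is \cite[Theorem 2.9]{gt-orbits}, combined with \cite[Lemma 8.4]{gt-orbits} to pass from a subprogression to $[L]$. We have doubled $\psi$ in order to use monomials in place of binomial coefficients.

\begin{proposition}[Decomposition into equidistributed pieces]\label{prop-decomp}
Let $H/\Delta$ have degree two, let $F$ be real with $\|F\|_{\Lip} \leq 1$, and let $g$ be a polynomial sequence. Let $A,B \geq 1$, and let $N$ be large in terms of $A$, $B$ and $H/\Delta$. There are a number $M$ with $\log N \leq M \ll \log^{O_B(1)} N$, and a partition of $[N]$ into $O(M^2 \log^A N)$ progressions $P$ of common difference at most $M$, such that
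\[ F(g(n)\Delta) = c_P + F_P(g_P(n)\Delta_P) + O(\log^{-A} N) \qquad (n \in P). \]
Here $|c_P| \leq 1$ and, for a constant $C_0$ depending only on $H/\Delta$,
\begin{itemize}
\item[(i)] $H_P/\Delta_P$ has degree two, dimension at most $\dim H$, and an $M^{C_0}$-rational Mal'cev basis;
\item[(ii)] $F_P$ has mean zero, $|F_P| \leq 2$ and $\|F_P\|_{\Lip} \leq M^{C_0}$;
\item[(iii)] $g_P$ is a polynomial sequence which is totally $M^{-B}$-equidistributed on $[N]$.
\end{itemize}
\end{proposition}

This is derived in \cite[\S 2]{gt-mobius} from the factorisation theorem \cite[Theorem 1.19]{gt-orbits}. We have only relabelled the parameter $B$.

\begin{proposition}[Transference]\label{prop-transfer}
Let $w$ tend to infinity sufficiently slowly with $N$, and put $W := \prod_{p \leq w} p$. For $0 \leq i \leq 3$ let $c_i$ be a bounded integer, let $0 \leq r_i < W$ be coprime to $W$, and let $u_i : \Z \to \R$ be supported on $[N^{3/5},N]$ with
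\[ |u_i(x)| \leq \frac{\varphi(W)}{W} \vartheta(Wx + r_i). \]
Suppose that there is a $j$ such that, for each nilmanifold $H/\Delta$ of degree two,
\[ \sup_{\|F\|_{\Lip} \leq 1} \sup_g \Big| \sum_x u_j(x) F(g(x)\Delta) \Big| = o(N). \]
Then for convex sets $\Omega \subseteq [-N,N]^2$ we have
\[ \sum_{(n,h) \in \Omega \cap \Z^2} \prod_{i=0}^3 u_i(n + ih + c_i) = o(N^2). \]
The conclusion is uniform over any family in which the hypothesis is uniform.
\end{proposition}

This combines results of \cite{gt-linear}. Proposition 6.4 there gives a common pseudorandom majorant for the $u_i$. Proposition 10.1 there, with the inverse theorem of \cite{gt-inverse}, shows that the normalised $U^3$ norm of $u_j$ is $o(1)$. The conclusion then follows from Lemma 4.4 and Proposition 7.1 there.

\end{document}
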